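\documentclass[a4paper, reqno, 11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb, amsmath, amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sZ}{\mathcal{Z}}
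\newcommand{\SU}{\mathrm{SU}}
\newcommand{\CP}{\CC\mathrm{P}}
\newcommand{\Nbar}{\overline{\NN}{}^r}
\newcommand{\Pan}{\Psi^{\mathrm{an}}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{An index theorem for elliptic operators on quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58B32; Secondary 19K56, 46L87, 58J42}
\keywords{Quantum groups; pseudodifferential calculus; local index formula; $K$-homology}

\begin{abstract}
Let $K_q$ be the $q$-deformation of a simply connected compact semisimple Lie group. We construct a twisted pseudodifferential calculus, with principal symbols, for the differential operators with variable coefficients on $K_q$. An operator is Fredholm if and only if its symbols are invertible, and its index is then a finite sum of residues of the symbols. Stable homotopy classes of invertible symbols form the $K$-homology of a classical space, the link of Vinberg's asymptotic semigroup. Every class is realized by a differential operator, and the index is the push-forward to a point. For $\SU_q(2)$ and the quantum projective spaces we obtain a formula of Atiyah--Singer type on the ordinary cosphere bundle.
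\end{abstract}

\maketitle

\section{Introduction}

A closed manifold comes with a theory of elliptic operators. Every differential operator has a principal symbol, the operator is Fredholm exactly when its symbol is invertible, and the Atiyah--Singer theorem computes the index from the symbol. If the $q$-deformation $K_q$ of a compact semisimple Lie group is to count as a noncommutative manifold, one should ask the same of it.

The index theory of quantum groups has so far concentrated on particular invariant operators. The local index formula of Connes and Moscovici \cite{CM95} was worked out for Dirac operators on $\SU_q(2)$ in \cite{Con, SDLSV}, by means of a quantum cosphere bundle, and an analogue for the Podle\'s sphere was found in \cite{NT05}. In higher rank one has the $K$-homology classes of the Dirac operator on $K_q$ \cite{NT11} and of the BGG complex for $\SU_q(3)$ \cite{VY15}.

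Matassa and Yuncken \cite{MY}, building on \cite{CM08}, took up the general operator. They showed that an algebra of differential operators extends to a twisted pseudodifferential calculus when it has a Laplacian whose symbol is central up to a suitable twist. This applies to quantum projective spaces \cite{Yun}. It does not provide a test for ellipticity, and they single out the differential operators on $K_q$ itself as lying beyond their framework.

The purpose of this article is to supply the elliptic theory of $K_q$, for every simply connected $K$ and every $0<q<1$. To our knowledge, no Fredholm criterion or index formula was previously available for general differential operators on these quantum groups.

Two new features appear. If $K$ has rank $r$, then there are $r$ Casimir operators whose eigenvalues have independent exponential growth rates. The order $\mu$ of an operator and the exponent $s$ of a Sobolev space $H^s$ are therefore \emph{weights}, and so are the exponents in the powers $\Delta^s$ of the Laplacian. Correspondingly there are $r$ principal symbols $\sigma_1,\dots,\sigma_r$, one for each maximal Levi subgroup.

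\begin{theorem}\label{thm:A}
Let $P$ be a square matrix of differential operators of order $\mu$ on $K_q$. Fix a real weight $s$ and put $b=\Delta^{s-\mu}P\Delta^{-s}$.
\begin{enumerate}
\item The operator $P:H^s\to H^{s-\mu}$ is bounded. It is Fredholm if and only if $\sigma=(\sigma_1(b),\dots,\sigma_r(b))$ is invertible.
\item In that case
\[
 \Ind P=\sum_{0\neq k\in\NN^r}\frac{(-1)^{|k|}}{k!}\,\tau_k\big(\sigma^{-1}\delta^k(\sigma)\big).
\]
The sum is finite, the derivations $\delta_1,\dots,\delta_r$ generate the twisting, and the $\tau_k$ are residues of zeta functions which depend only on principal symbols.
\end{enumerate}
\end{theorem}

We call such an operator \emph{elliptic}. The topological side of the theory takes place on a classical space. Let $\xi_{\omega_i}$ be unit highest weight vectors in the fundamental representations $V_{\omega_i}$ of $K$, and put
\[
 X=\Big\{\big(t_i^{1/2}\,|g\xi_{\omega_i}\rangle\langle g'\xi_{\omega_i}|\big)_{i}\ :\ g,g'\in K,\ t_i\ge0,\ \textstyle\sum t_i=1\Big\}\subset\bigoplus_{i}\End(V_{\omega_i}).
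\]
This is the link of the vertex in Vinberg's asymptotic semigroup \cite{Vin}. It is a quotient of the cosphere bundle $S^*K$, and equals $S^*K$ when $K=\SU(2)$.

\begin{theorem}\label{thm:B}
Let $\Sigma$ be the $C^*$-algebra of principal symbols on $K_q$. There are canonical isomorphisms
\[
 K_j(\Sigma)\cong K_{j+1}(X),\qquad j\in\ZZ/2,
\]
with the $K$-homology of $X$. Every element of $K_0(X)$ is the symbol class $[P]$ of an elliptic differential operator, and $\Ind P$ is the image of $[P]$ under $K_0(X)\to K_0(\mathrm{pt})=\ZZ$.
\end{theorem}

On each stratum of $X$, the isomorphism is given by the classical limit of the symbol followed by Poincar\'e duality. The differential operators themselves behave quite differently from their classical counterparts. Scalar elliptic operators on $K$ have index zero \cite{AS}, whereas on $K_q$ every integer occurs.

\subsection{Summary of results}

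Section \ref{sec:Sobolev} introduces the Sobolev spaces and differential operators. In Section \ref{sec:PsiDO} we construct the calculus and prove the Fredholm criterion. We do this for a class of Toeplitz algebras in several variables, of which the quarter-plane algebra of \cite{DH} is the abelian prototype. In one variable these algebras were studied by Bhattacharjee, Giselsson and Neshveyev \cite{BGN}, extending work of Vaes and Vergnioux \cite{VV}. They identified the quotient by the compact operators subject to a conjecture on Clebsch--Gordan coefficients, which they verified for certain weights of $\SU(n)$. We need an estimate of this kind in all types, uniformly along the walls of the Weyl chamber, and prove it in Appendix \ref{sec:CG}.

In Section \ref{sec:DO} we show that normalized differential operators belong to the calculus and are dense in it. Section \ref{sec:zeta} contains the local index formula. Its derivation from zeta functions follows the method of \cite{MN, LM}. The main work is to continue the zeta functions of parametrices, which we do with a Koszul-type identity.

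Theorem \ref{thm:B} is proved in Section \ref{sec:top}. It is in the spirit of Atiyah's description of $K$-homology \cite{Ati}, and its closest classical relative is the classification of elliptic operators on manifolds with corners in \cite{NSS}. The proof uses the deformation theorem of Neshveyev and Tuset \cite{NT12}.

Section \ref{sec:examples} gives an explicit computation on $\SU_q(2)$ and applies the theory to differential operators on quantum projective spaces. Differential operators on the other quantum flag manifolds are not covered by our results.

\section{Sobolev theory and differential operators}\label{sec:Sobolev}

\subsection{Conventions}

We refer to \cite{KS, VY20} for the facts in this subsection. Let $G$ be a simply connected compact semisimple Lie group, with weight lattice $\mathbf P$, simple roots $\alpha_k$, fundamental weights $\omega_k$, Weyl group $W$ and $\rho=\sum\omega_k$. The invariant form is normalized so that short roots have square length $2$. Let $\mathsf K_\nu$ act on vectors of weight $\beta$ by $q^{(\nu,\beta)}$. We use generators $E_k=F_k^*$ of $\sU_q(\mathfrak g)$ with coproduct
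\[
 \hat\Delta(Y)=Y\otimes\mathsf K_{\alpha_k/2}+\mathsf K_{-\alpha_k/2}\otimes Y,\qquad Y=E_k,F_k.
\]
A \emph{module} is a finite dimensional unitary representation of $G_q$. The irreducible module $V_\lambda$ has a unit highest weight vector $\xi_\lambda$ and quantum dimension
\begin{equation}\label{eq:qdim}
 d_\lambda=\prod_{\alpha>0}\frac{[(\lambda+\rho,\alpha)]}{[(\rho,\alpha)]},\qquad [x]=\frac{q^{-x}-q^x}{q^{-1}-q}.
\end{equation}
It has a real structure $v\mapsto\bar v$ which fixes $\xi_\lambda$ and commutes with the generators.

The algebra $\sO(G_q)$ is spanned by the matrix coefficients $c_{w,v}=\ip{w,\,\cdot\,v}$, with $c_{w,v}c_{w',v'}=c_{w\otimes w',v\otimes v'}$. Its $C^*$-completion is $C(G_q)$. For vectors in $V_\lambda$, the Haar state satisfies
\begin{equation}\label{eq:Schur}
 h(c_{w,v}^*c_{w',v'})=d_\lambda^{-1}\ip{w',\mathsf K_{-2\rho}w}\ip{v,v'}.
\end{equation}

The universal $R$-matrix $\sR$ is the product of the Cartan factor, acting by $q^{(\beta,\beta')}$ on tensors of weights $\beta,\beta'$, and a unipotent factor which raises weights in the first leg and lowers them in the second. It satisfies $\sR^*=\sR_{21}$. With $\Omega(\lambda)=(\lambda,\lambda+2\rho)$,
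\begin{equation}\label{eq:M}
 M:=(\sR_{21}\sR)^{-1}\ \text{ acts on }V_{\lambda'}\subset V_\mu\otimes V_\lambda\text{ by }\ q^{\Omega(\mu)+\Omega(\lambda)-\Omega(\lambda')}.
\end{equation}

\subsection{Sobolev spaces}

Now let the group be $K$, and let $0<q<1$. Put $[w\otimes v]=c_{\mathsf K_\rho\bar w,v}$. By \eqref{eq:Schur}, the maps $w\otimes v\mapsto d_\lambda^{1/2}[w\otimes v]$ identify
\begin{equation}\label{eq:PW}
 L^2(K_q)=\bigoplus_\lambda V_\lambda\otimes V_\lambda.
\end{equation}
For $z\in\mathbf P\otimes\CC$, let $\Delta^z$ act on the summand $\lambda$ by $q^{-2(\lambda+\rho,z)}$. For $s\in\mathbf P\otimes\RR$, the \emph{Sobolev space} $H^s$ is the completion of $\sO(K_q)$ in the norm $\|\Delta^sf\|$. The \emph{twisting} is $\Theta^z=\Delta^z\,\cdot\,\Delta^{-z}$.

\subsection{Differential operators}

The algebra $\sO(K_q)$ acts on itself by left multiplication, and the enveloping algebra acts by $Y\triangleright c_{w,v}=c_{w,Yv}$. For dominant $\mu$, let $\sU_\mu$ be the span of the entries of the matrix obtained by representing the first leg of $M$ on $V_\mu$. The sum of the $\sU_\mu$ is the locally finite part of the enveloping algebra \cite{JL, VY20}. Write $\mu'\le\mu$ if $\mu-\mu'\in\sum\RR_{\ge0}\alpha_i$.

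\begin{definition}
The space of \emph{differential operators of order (at most) $\mu$} on $K_q$ is
\[
 \sD^\mu=\sum_{\mu'\le\mu}\sO(K_q)\,\sU_{\mu'}.
\]
\end{definition}

The union of the $\sD^\mu$ is the Heisenberg double, which is the usual algebra of quantum differential operators on the group. The hexagon identities show that $\hat\Delta(\sU_\mu)$ has second leg in $\sU_\mu$, and that $\sU_\mu\sU_\kappa$ is spanned by the entries of $M$ on $V_\mu\otimes V_\kappa$. Thus $\sD^\mu\sD^\kappa\subset\sD^{\mu+\kappa}$.

The quantum trace of $M$ over $V_\mu$ is the Casimir operator $\sum_\nu\Delta^\nu$, summed over the weights of $V_\mu$ with multiplicity. Since orbit sums are linear combinations of characters,
\begin{equation}\label{eq:Z}
 Z_\mu:=\sum_{w\in W}\Delta^{w\mu}\in\sD^\mu,\qquad\text{and}\qquad \|Z_\mu\Delta^{-\mu}-1\|\to0\ \text{ as }\mu\to\infty.
\end{equation}
Here $\mu\to\infty$ means that all coordinates tend to infinity. The limit holds because $\|\Delta^{w\mu-\mu}\|=q^{2(\rho,\mu-w\mu)}$.

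\section{Pseudodifferential operators}\label{sec:PsiDO}

\subsection{Operators of order zero}

It costs nothing to work in greater generality. Let $0<q\le1$ and $I=\{1,\dots,r\}$. Fix $G$ and nonzero dominant weights $\gamma_1,\dots,\gamma_r$, no two of which involve a common fundamental weight. Put
\[
 \gamma(n)=\sum_i n_i\gamma_i,\qquad H_n=V_{\gamma(n)},\qquad H=\bigoplus_{n\in\NN^r}H_n .
\]
By \eqref{eq:PW}, we recover $H=L^2(K_q)$ by taking $G=K\times K$ and $\gamma_i=(\omega_i,\omega_i)$.

Write $e_i$ for the standard basis of $\ZZ^r$, $\Pi_n$ for the projection onto $H_n$, and $N_i=\sum n_i\Pi_n$. An operator has \emph{degree} $m$ if it maps each $H_n$ into $H_{n+m}$. We denote all the highest weight vectors by $\xi$, and let $\iota:H_{m+n}\to H_m\otimes H_n$ be the isometric intertwiner with $\iota\xi=\xi\otimes\xi$. These maps are coassociative. For $v\in H_m$, the left and right creation operators on $H$ are
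\[
 S_vx=\iota^*(v\otimes x),\qquad R_vx=\iota^*(x\otimes v).
\]

\begin{definition}
The algebra $\Psi$ of \emph{pseudodifferential operators of order zero} is the unital $C^*$-algebra generated by the $S_v$ with $v\in H_{e_i}$, $i\in I$.
\end{definition}

Since $S_vS_w=S_{\iota^*(v\otimes w)}$, the algebra $\Psi$ contains every $S_v$. If $(v_a)$ is an orthonormal basis of $H_m$, then $\sum_aS_{v_a}S_{v_a}^*=\sum_{n\ge m}\Pi_n$. Hence $\Psi$ contains $C(\Nbar)$, acting by functions of $N$, where $\overline\NN=\NN\cup\{\infty\}$. It also contains the compact operators $\KK$, because $S_v\Pi_0S_w^*=|v\rangle\langle w|$. We put $\Sigma=\Psi/\KK$.

We shall need to vary $q$ in a compact interval $Q\subset(0,1]$. Realize each $V_\lambda$ on a fixed Hilbert space, with fixed $\xi_\lambda$, so that the generators depend continuously on $q$ \cite[Lemma 1.1]{NT11}. Let $\Psi_Q$ be the $C^*$-algebra of bounded families $(b_q)_{q\in Q}$ generated by $C(Q)$ and the families $S_v$.

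A \emph{tensor operator} is a bounded intertwiner $T:V\otimes H\to H$, where $V$ is a module. Its \emph{components} are $T_v=T(v\otimes\cdot\,)$, and $T_n$ denotes its restriction to $V\otimes H_n$. It is a finite sum of homogeneous tensor operators. Let $\mathsf U$ be the unitary corepresentation of $C(G_q)$ on $H$, and put $\Ad(b)=\mathsf U(b\otimes1)\mathsf U^*$. The intertwining property is equivalent to
\begin{equation}\label{eq:Ad}
 \Ad(T_v)=\sum_aT_{v_a}\otimes c_{v_a,v},
\end{equation}
for an orthonormal basis $(v_a)$ of $V$. Every polynomial in the $S_v$ and $S_v^*$ is a component of a tensor operator with components in $\Psi$. In particular $\Ad(\Psi)\subset\Psi\otimes C(G_q)$.

\subsection{Levi subgroups}

For nonempty $J\subset I$, let $L_J\subset G$ be the Levi subgroup whose simple roots are those orthogonal to all $\gamma_j$, $j\in J$. We use the same letter for its quantization. In any module, let $p_J$ be the projection onto the $L_J$-submodule generated by the highest weight vectors of $G_q$. These projections commute with intertwiners. The space $p_JV_\lambda$ is the irreducible $L_J$-module of highest weight $\lambda$. It is the sum of the weight spaces whose weights differ from $\lambda$ by sums of roots of $L_J$.

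Define $p_J^-$ in the same way, using lowest weight vectors and the simple roots orthogonal to the lowest weights of $V_{\gamma_j}$, $j\in J$. Put
\[
 \vartheta(\ell)=(1+q^{-2}+\dots+q^{-2(\ell-1)})^{-1/2}\le\min(\ell^{-1/2},q^{\ell-1}).
\]
The following estimate is proved in Appendix \ref{sec:CG}.

\begin{lemma}\label{lem:CG}
For each module $V$ there is a constant $C$, uniform for $q\in Q$, such that whenever $\ell=\min_{j\in J}n_j\ge1$,
\[
 \|p_J-1\otimes p_J\|_{V\otimes H_n}\le C\vartheta(\ell),\qquad
 \|p_J^--p_J^-\otimes1\|_{H_n\otimes V}\le C\vartheta(\ell).
\]
\end{lemma}

For an intertwiner $T:V\otimes H_n\to V'$, we call $T^J=p_JT(1\otimes p_J)$ its \emph{compression}.

\begin{corollary}\label{cor:compress}
With $\ell$ as above, the following hold.
\begin{enumerate}
\item $\|p_JT-T(1\otimes p_J)\|\le C\vartheta(\ell)\|T\|$.
\item If $C\vartheta(\ell)\le\frac12$, then $\|T\|\le2\|T^J\|$.
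\item If $C\vartheta(\ell)\le\frac12$, then every $L_J$-intertwiner $V\otimes p_JH_n\to p_JV'$ is the compression of a unique $T$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from $p_JT=Tp_J$. An intertwiner attains its norm on a highest weight vector, so $\|T\|=\|p_JTp_J\|\le\|T^J\|+C\vartheta(\ell)\|T\|$. This gives (2), and the uniqueness in (3). The $L_J$-modules $p_J(V\otimes H_n)$ and $V\otimes p_JH_n$ are isomorphic, since their projections are at distance less than one. The two spaces of intertwiners in (3) therefore have the same dimension.
\end{proof}

\subsection{Principal symbols}

For $m\in\NN^J$, the map $\iota$ sends $p_JH_{n+m}$ onto $p_JH_n\otimes\xi$. We use it to identify these spaces, so that as $L_J$-modules $p_JH_{n+m}$ and $p_JH_n$ differ by a character. Using $\xi\otimes p_JH_n$ gives the same identification. We can thus define $p_JH_n$ for all $n\in\ZZ^J\times\NN^{I\setminus J}$. Let $\sH_J\supset p_JH$ be the direct sum of these spaces, with translation unitaries $\sh^m$, $m\in\ZZ^J$. On $H$ or $\sH_J$, let $\chi_{J,\ell}$ be the projection onto the summands with $n_j\ge\ell$ for all $j\in J$.

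\begin{lemma}\label{lem:base}
There is a unique $*$-homomorphism $\sigma_J^e$ from $\Psi$ to the translation invariant operators on $\sH_J$ such that
\begin{equation}\label{eq:limit}
 \|(p_Jbp_J-\sigma_J^e(b))\chi_{J,\ell}\|\to0\qquad(\ell\to\infty).
\end{equation}
For $b\in\Psi_Q$ the convergence is uniform in $q$.
\end{lemma}

\begin{proof}
By coassociativity, $p_JS_vp_J$ is the restriction of a translation invariant operator, which we take as $\sigma_J^e(S_v)$. By Corollary \ref{cor:compress}(1), the commutators of $p_J$ with $S_v$ and $S_v^*$ tend to zero on the range of $\chi_{J,\ell}$. So \eqref{eq:limit} holds for a polynomial $b$ in the generators, if $\sigma_J^e(b)$ denotes the same polynomial in their images. Multiplication by $\chi_{J,\ell}$ does not change the norm of a translation invariant operator. Hence $\sigma_J^e(b)$ is determined by \eqref{eq:limit} and has norm at most $\|b\|$. Now extend by continuity.
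\end{proof}

One should think of $\sigma_J^e(b)$ as the symbol at a base point. Moving the base point by the quantum group gives the symbol itself.

\begin{definition}
The \emph{principal symbol along $J$} is the $*$-homomorphism
\[
 \sigma_J=(\sigma_J^e\otimes\id)\circ\Ad:\Psi\to\mathbb L(\sH_J)\otimes C(G_q).
\]
We write $\sigma_i$ for $\sigma_{\{i\}}$, and abbreviate $\{i\}$ similarly elsewhere.
\end{definition}

For instance,
\begin{equation}\label{eq:symbolS}
 \sigma_J(S_v)=\sh^{e_j}\otimes c_{\xi,v}\qquad(j\in J,\ v\in H_{e_j}).
\end{equation}

\begin{proposition}\label{prop:kernel}
For $b\in\Psi$, we have $\sigma_J(b)=0$ if and only if $\|b\chi_{J,\ell}\|\to0$. For $b\in\Psi_Q$, we have $\sigma_J(b_q)=0$ for all $q$ if and only if this convergence is uniform in $q$.
\end{proposition}

\begin{proof}
We treat both statements together. One implication follows from $\sigma_J(\chi_{J,\ell})=1$. For the other, suppose that the symbol vanishes. Let $\varphi$ be a functional on $C(G_q)$ supported on finitely many Peter--Weyl components, depending continuously on $q$. Then $b^\varphi=(\id\otimes\varphi)\Ad(b)$ is a component of a tensor operator $T$, all of whose components are of this same form. They are killed by $\sigma_J^e$, since $\sigma_J^e(b^\varphi)=(\id\otimes\varphi)\sigma_J(b)$. By \eqref{eq:limit} and Corollary \ref{cor:compress}(2), $\|b^\varphi\chi_{J,\ell}\|\to0$.

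It remains to approximate $b$ by such elements, uniformly in $q$. Take $\varphi=h(x^*\cdot x)$, where $x$ is a linear combination of characters with $h(x^*x)=1$. The fusion rules do not depend on $q$, so the value of this state on the character of a module $V$ is the classical integral of that character against $|x|^2$. Let $|x|^2$ concentrate at the identity of $G$. The contraction $(\varphi(c_{v_a,v_{a'}}))_{a,a'}$ then has trace tending to $\dim V$, and so tends to the identity matrix uniformly in $q$. By \eqref{eq:Ad}, $b^\varphi\to b$ for polynomials in the generators. The maps $b\mapsto b^\varphi$ are contractive, so this holds for all $b$.
\end{proof}

\begin{theorem}\label{thm:Fredholm}
The map $\sigma=(\sigma_1,\dots,\sigma_r)$ has kernel $\KK$, and so identifies $\Sigma$ with the algebra of principal symbols. A square matrix $b$ over $\Psi$ is Fredholm if and only if every $\sigma_i(b)$ is invertible.
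\end{theorem}

\begin{proof}
An operator $b$ is compact if and only if $\|b\chi_{i,\ell}\|\to0$ for each $i$. The first claim is therefore Proposition \ref{prop:kernel}. The second follows from Atkinson's theorem and spectral permanence.
\end{proof}

\subsection{Analytic operators}

From here until the end of Section \ref{sec:zeta} we assume $q<1$, so that $\vartheta(\ell)$ decays exponentially.

\begin{definition}\label{def:an}
An operator $b\in\Psi$ is \emph{analytic} if there are $C,\varepsilon>0$ such that
\[
 \|\Pi_{n'}b\,\Pi_n\|\le Ce^{-\varepsilon|n-n'|},\qquad \|\Pi_{n'}[R,b]\Pi_n\|\le Ce^{-\varepsilon n_i}
\]
for all $n,n',i$, whenever $R=R_v$ or $R_v^*$ with $v\in H_{e_i}$ a unit vector. We write $\Pan$ for the set of analytic operators.
\end{definition}

Put $\delta_i=[N_i,\cdot\,]$ and $\theta_z(b)=e^{-z\cdot N}be^{z\cdot N}$ for $z\in\CC^r$. On $K_q$, the family $\theta_z$ is the twisting $\Theta^z$ after a linear change of variables.

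\begin{lemma}\label{lem:parametrix}
The set $\Pan$ is a $*$-algebra, stable under the $\delta_i$. If a square matrix $b$ over $\Pan$ is Fredholm, then there is a matrix $c$ over $\Pan$ such that $1-bc$ and $1-cb$ have finite rank.
\end{lemma}

\begin{proof}
The first condition of Definition \ref{def:an} says that $\theta_z(b)$ is a bounded holomorphic function on a strip about $i\RR^r$. This property passes to products, adjoints and inverses. Given it, the geometric mean of the two bounds shows that the blocks of $[R,b]$ are $O(e^{-\varepsilon(n_i+|n-n'|)/2})$. This gives stability under adjoints, under the $\delta_i$, and under $\theta_z$ for small $z$. By Schur's test, it also shows that the second condition amounts to the boundedness of $[R,b]e^{\varepsilon N_i}$ for small $\varepsilon>0$. The Leibniz rule and the identity
\[
 [R,b^{-1}]e^{\varepsilon N_i}=-b^{-1}\,[R,b]e^{\varepsilon N_i}\,\theta_{\varepsilon e_i}(b^{-1})
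\]
now show that matrices over $\Pan$ are closed under products and inverses.

If $b$ is Fredholm, then $b^*b+\Pi$ is invertible for a sufficiently large finite sum $\Pi$ of the $\Pi_n$. Take $c=(b^*b+\Pi)^{-1}b^*$.
\end{proof}

The following criterion is how one recognizes pseudodifferential operators in practice.

\begin{proposition}\label{prop:recognize}
Let $T$ be a homogeneous tensor operator whose compressions satisfy
\[
 \|T^i_{n+ke_i}-T^i_n\|\le Ce^{-\varepsilon n_i}\qquad(i\in I,\ n\in\NN^r,\ k\ge0).
\]
Then its components belong to $\Pan$.
\end{proposition}

\begin{proof}
Let $m$ be the degree of $T$, and consider the intertwiners
\begin{align*}
 A&=T_{n+ke_i}(1\otimes\iota^*)-\iota^*(T_n\otimes1):&V\otimes H_n\otimes H_{ke_i}&\to H_{n+m+ke_i},\\
 B&=\iota T_{n+ke_i}-(T_n\otimes1)(1\otimes\iota):&V\otimes H_{n+ke_i}&\to H_{n+m}\otimes H_{ke_i}.
\end{align*}
Put $D=T^i_{n+ke_i}-T^i_n$. By Corollary \ref{cor:compress}(1), up to errors $O(\vartheta(n_i))$ we have $A^*\xi=D^*\xi\otimes\xi$, and $Bx=Dx\otimes\xi$ for unit vectors $x\in V\otimes p_iH_{n+ke_i}$. Now $\|A\|=\|A^*\xi\|$, and Corollary \ref{cor:compress}(2) applies to $B$. After decreasing $\varepsilon$, both $A$ and $B$ are therefore $O(e^{-\varepsilon n_i})$, uniformly in $k$. For $k=1$ these are the required commutator estimates.

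We must still show that $T_v\in\Psi$. For $x:H_n\to H_{n+m}$ and $k\in\NN^r$, write $x^{(k)}=\iota^*(x\otimes1)\iota:H_{n+k}\to H_{n+m+k}$. These operations are contractive, $(x^{(k)})^{(k')}=x^{(k+k')}$, and
\begin{equation}\label{eq:Wick}
 \bigoplus_k\big(|w\rangle\langle w'|\big)^{(k)}=S_wS_{w'}^*.
\end{equation}
Fix $\ell$ and let $\bar n_i=\min(n_i,\ell)$. Applying the bound on $A(1\otimes\iota)$ in one coordinate at a time, we find that $T_v|_{H_n}$ is within $O(e^{-\varepsilon\ell})$ of $(T_v|_{H_{\bar n}})^{(n-\bar n)}$. By \eqref{eq:Wick}, the direct sum of the latter operators is a finite sum of terms $S_wS_{w'}^*f$ with $f\in C(\Nbar)$. Let $\ell\to\infty$.
\end{proof}

\section{From differential operators to pseudodifferential operators}\label{sec:DO}

In this section $H=L^2(K_q)$, and we identify $\NN^r$ with the dominant weights of $K$. Here $L_J$ denotes the Levi subgroup of $K$ with simple roots $\alpha_i$, $i\notin J$, so that the Levi subgroup of $G$ is its square. Let $\rho_J$ be half the sum of its positive roots. The analogue of \eqref{eq:PW} identifies $\sH_J$ with $L^2(L_{J,q})$. We write $b_\nu$ for the part of degree $\nu$ of an operator $b$.

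\begin{proposition}\label{prop:mult}
For $a\in\sO(K_q)$, every $a_\nu$ belongs to $\Pan$. The operator $\sigma_J^e(a)$ is multiplication by the restriction of $a$ to $L_{J,q}$.
\end{proposition}

\begin{proof}
Let $a=[w\otimes v]$ with $w,v\in V$. Multiplying matrix coefficients shows that $a_\nu=T_{w\otimes v}$, where, after reordering the legs,
\begin{equation}\label{eq:mult}
 T_\lambda=\Big(\frac{d_\lambda}{d_{\lambda+\nu}}\Big)^{1/2}\sum_\phi\phi\otimes\phi .
\end{equation}
Here $\phi$ runs over an orthonormal basis of real coisometric intertwiners $V\otimes V_\lambda\to V_{\lambda+\nu}$.

Suppose $\ell=\min_{j\in J}\lambda_j$ is large, and apply Corollary \ref{cor:compress} to the group $K$. The compressions $\phi^J$ form a real basis of the $L_J$-intertwiners $V\otimes p_JV_\lambda\to p_JV_{\lambda+\nu}$. This basis has at most $\dim V$ elements and is orthonormal up to $O(\vartheta(\ell))$. Hence $\sum\phi^J\otimes\phi^J$ is within $O(\vartheta(\ell))$ of the corresponding sum for $L_J$. The latter is independent of the choice of real orthonormal basis, and is unchanged by translating $\lambda$ in $\ZZ^J$.

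By \eqref{eq:qdim}, the ratios $d_\lambda/d_{\lambda+\nu}$ are bounded above and below. Each is within $O(q^{2\ell})$ of $q^{2(\nu,\rho-\rho_J)}$ times the corresponding ratio for $L_J$. So Proposition \ref{prop:recognize} applies. Moreover, the limit of the compressions is formula \eqref{eq:mult} for $L_J$, with $w$ replaced by $\mathsf K_{\rho-\rho_J}w$. This is multiplication by the restriction of $c_{\mathsf K_\rho\bar w,v}$.
\end{proof}

Thus $\sigma_J(a)$ is the quantum version of the function $(g,g')\mapsto a(g\,\cdot\,g')$, with values in multiplication operators on $L_J$.

\begin{proposition}\label{prop:DO}
If $P\in\sD^\mu$, then $\Delta^{s-\mu}P\Delta^{-s}\in\Pan$ for every $s$.
\end{proposition}

\begin{proof}
Let $\mu'\le\mu$, and let $u=(c_{v_a,v_{a'}})$ be the unitary matrix of coefficients of $V_{\mu'}$, acting on $V_{\mu'}\otimes H$. It satisfies $u\hat\Delta(Y)=(1\otimes Y)u$. Hence \eqref{eq:M} reads $M=q^{\Omega(\mu')}u^*q^{-\Omega}u\,q^{\Omega}$, that is,
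\begin{equation}\label{eq:Mexpansion}
 M\Delta^{-\mu}=\sum_\nu q^{\Omega(\mu')-(\nu,\nu)}\,u^*u_\nu\,\Delta^{\nu-\mu}.
\end{equation}
The sum is over the distinct weights of $V_{\mu'}$. Since $\nu\le\mu$, the operator $\Delta^{\nu-\mu}$ is a multiple of $\prod_iq^{t_iN_i}$ with $t_i\ge0$, and so lies in $\Pan$. By Proposition \ref{prop:mult}, $P\Delta^{-\mu}$ is a finite sum of homogeneous elements of $\Pan$. The twisting $\Theta^{s-\mu}$ multiplies each of them by a scalar.
\end{proof}

Together with Theorem \ref{thm:Fredholm}, this proves Theorem \ref{thm:A}(1). The symbols can be read off from \eqref{eq:Mexpansion}: to apply $\sigma_J^e$, restrict $u$ to $L_J$ and keep the terms for which $\mu-\nu$ is in the span of the roots of $L_J$.

Next we show that the calculus is no larger than it has to be.

\begin{theorem}\label{thm:dense}
The operators $P\Delta^{-\mu}$, with $\mu$ dominant and $P\in\sD^\mu$, are norm dense in $\Psi$. Every class in $K_1(\Sigma)$ is the symbol class of an elliptic matrix of differential operators $P:H^\mu\to H^0$.
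\end{theorem}

\begin{proof}
Let $\sA$ be the closure of this set. By \eqref{eq:Z}, $PZ_\kappa\Delta^{-\mu-\kappa}\to P\Delta^{-\mu}$ as $\kappa\to\infty$. Finitely many elements of $\sA$ can therefore be approximated using a common order, and $\sA$ is a linear space. It is stable under left multiplication by $\sO(K_q)$. Since $\sD^\mu\subset\sD^{\mu+\alpha_i}$ for large $\mu$, it is stable under right multiplication by the $\Delta^{-\alpha_i}$, and these generate $C(\Nbar)$.

We claim that $\sA$ contains the homogeneous parts of its elements. Let $b=\sum_\nu b_\nu$ belong to $\sD^\mu\Delta^{-\mu}$. For all $j\ge0$, the space $\sA$ contains
\[
 Z_\kappa^j\,b\,\Delta^{-j\kappa}=\sum_\nu b_\nu f_\nu^j,\qquad f_\nu(\lambda)=\frac{Z_\kappa(\lambda+\nu)}{\Delta^\kappa(\lambda)}.
\]
Where $\lambda+\nu$ is not dominant, $b_\nu$ vanishes and we set $f_\nu(\lambda)=q^{-2(\nu,\kappa)}$. Then $f_\nu\in C(\Nbar)$, and $q^{2(\nu,\kappa)}f_\nu\to1$ uniformly as $\kappa\to\infty$. If $\kappa$ is a large multiple of a generic regular weight, the finitely many differences $f_\nu-f_{\nu'}$ are invertible. Inverting a Vandermonde matrix over $C(\Nbar)$ gives $b_\nu\in\sA$.

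It follows that $\sA$ is the closed span of its homogeneous elements, and is stable under left multiplication by $C(\Nbar)$ and by every $a_\nu$ with $a\in\sO(K_q)$. For $w,v\in V_{\omega_i}$, formula \eqref{eq:mult} gives
\[
 S_{w\otimes v}=[w\otimes v]_{\omega_i}\,(d_{\lambda+\omega_i}/d_\lambda)^{1/2}.
\]
So $\sA$ is stable under left multiplication by the generators of $\Psi$ and their adjoints. As $1\in\sA$, we get $\sA=\Psi$. The last statement follows because invertible symbols form an open set.
\end{proof}

\begin{corollary}
Every integer is the index of a scalar elliptic differential operator on $K_q$.
\end{corollary}

\begin{proof}
The diagonal entry of $M$ at the lowest weight vector of $V_\rho$ is $\mathsf K_{2\rho}$. Thus $\mathsf K_{2\rho}\Delta^{-\rho}\in\Psi$. The largest eigenvalue of this operator is isolated, and its eigenspace consists of the vectors of lowest weight in the second leg of \eqref{eq:PW}. The flip of the two legs normalizes $\Psi$. Hence $\Psi$ contains the projection $e$ onto the sum of the lowest weight lines of the $H_{ke_1}$, $k\ge0$.

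If $\eta\in H_{e_1}$ is a unit lowest weight vector, then $S_\eta$ acts on the range of $e$ as a unilateral shift. So $S_\eta e+1-e$ has index $-1$. Approximate its powers and their adjoints by Theorem \ref{thm:dense}.
\end{proof}

\section{Zeta functions}\label{sec:zeta}

We return to the setting of Section \ref{sec:PsiDO}. For $b\in\Pan$, put
\[
 t_b(n)=\Tr(b\,\Pi_n),\qquad \zeta_b(z)=\Tr(be^{-z\cdot N})=\sum_nt_b(n)e^{-z\cdot n}.
\]
Since $\dim H_n$ is a polynomial in $n$, the series converges when all $\operatorname{Re}z_i>0$. On $K_q$ this is $\Tr(b\Delta^{-z})$, up to a linear change of variables and an exponential factor.

\subsection{Meromorphic continuation}

\begin{proposition}\label{prop:zeta}
Let $m_i=\dim H_{e_i}$. For $b\in\Pan$, the function
\[
 \prod_i(1-e^{-z_i})^{m_i}\,\zeta_b(z)
\]
extends to a bounded holomorphic function on a region $\operatorname{Re}z_i>-\varepsilon'$. The region and the bound depend only on the constants in Definition \ref{def:an}.
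\end{proposition}

\begin{proof}
We may replace $b$ by its part of degree zero. Extend $t_b$ by zero to $\ZZ^r$, and let $\nabla_it(n)=t(n)-t(n-e_i)$. It suffices to prove that, for each $i$,
\begin{equation}\label{eq:difference}
 |\nabla_i^{m_i}t_b(n)|\le C\dim(H_n)\,e^{-\varepsilon n_i}.
\end{equation}
Indeed, the function in question has coefficients $\prod_i\nabla_i^{m_i}t_b(n)$, and these then decay exponentially in $\max_in_i$.

Fix $i$. Let $\Lambda_k$ be the module with the same character as the $k$th exterior power of the classical representation $V_{\gamma_i}$. For $n_i\ge m_i$ put
\[
 \sE^\pm(n)=\bigoplus_{(-1)^k=\pm1}H_{n-ke_i}\otimes\Lambda_k .
\]
Then $\nabla_i^{m_i}t_b(n)$ is the difference of the traces of $b\otimes1$ on $\sE^+(n)$ and $\sE^-(n)$. We will construct an isomorphism between these spaces which almost commutes with $b\otimes1$.

Since $\gamma_i$ is one of the weights $\nu$ of $V_{\gamma_i}$,
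\[
 \sum_k(-1)^ke^{-k\gamma_i}\operatorname{ch}\Lambda_k=\prod_\nu(1-e^{\nu-\gamma_i})=0 .
\]
By Weyl's formula, $\sE^+(n)$ and $\sE^-(n)$ have the same character. Fix a large $\ell$ and a unitary intertwiner $\Phi:\sE^+(\ell e_i)\to\sE^-(\ell e_i)$. For $n_i\ge\ell$, use the embeddings $\iota:\sE^\pm(n)\to H_{n-\ell e_i}\otimes\sE^\pm(\ell e_i)$ to define contractions
\[
 \Phi_n=\iota^*(1\otimes\Phi)\iota:\sE^+(n)\to\sE^-(n).
\]
We have $\iota x=\sum_aR_{v_a}^*x\otimes v_a$. So in bases of the $\Lambda_k$, the entries of $\Phi_n$ are restrictions of polynomials in the $R_v$ and $R_v^*$, $v\in H_{e_i}$, which do not depend on $n$. Therefore
\begin{equation}\label{eq:almost}
 \|\Phi_n(b\otimes1)-(b\otimes1)\Phi_n\|\le Ce^{-\varepsilon n_i}.
\end{equation}

We claim that $\Phi_n$ is invertible with $\|\Phi_n^{-1}\|\le2$. On $\sE^\pm(n)$, consider the projections $p=p_i^-$ and $\tilde p=\bigoplus_kp_i^-\otimes1$. By Lemma \ref{lem:CG}, we may choose $\ell$ so that $\|p-\tilde p\|\le\frac1{10}$ whenever $n_i\ge\ell$. Since $\Phi$ commutes with $p$, the operator $\tilde p\Phi\tilde p$ is bounded below by $\frac8{10}$ on the range of $\tilde p$.

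The map $\iota$ identifies $\tilde p\,\sE^\pm(n)$ with $p_i^-H_{n-\ell e_i}\otimes\tilde p\,\sE^\pm(\ell e_i)$, because each $p_i^-H_{ke_i}$ is a line. Under this identification $\tilde p\Phi_n\tilde p=1\otimes\tilde p\Phi\tilde p$. So for a unit vector $x$ in the range of $p$,
\[
 \|\Phi_nx\|\ge\|\Phi_n\tilde px\|-\tfrac1{10}\ge\tfrac8{10}\cdot\tfrac9{10}-\tfrac1{10}>\tfrac12 .
\]
The intertwiner $\Phi_n^*\Phi_n$ attains its least eigenvalue on a lowest weight vector, which lies in the range of $p$. The two spaces have equal dimension, so the claim follows.

Conjugating by $\Phi_n$ and using \eqref{eq:almost} gives \eqref{eq:difference} for $n_i\ge\ell$. For $n_i<\ell$ it is trivial.
\end{proof}

\subsection{Residues}

For $0\ne k\in\NN^r$, let $\tau_k(b)$ be the coefficient of $z^{-k}$ in the Laurent expansion of $\zeta_b$ at $0$. It vanishes unless $k_i\le m_i$ for all $i$. Classically, a residue involves lower order terms of the symbol. Here the principal symbol is enough.

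\begin{proposition}\label{prop:local}
Let $J=\{j:k_j>0\}$. Then $\tau_k(b)$ depends only on $\sigma_J(b)$. If $b\in\Pan$ is compact, then $t_b$ decays exponentially.
\end{proposition}

\begin{proof}
Write $b(n)=\Pi_nb\,\Pi_n$. The quantum partial trace of the projection $\iota\iota^*$ on $H_n\otimes H_{e_j}$ is a scalar. Explicitly, for a weight basis $(v_a)$ of $H_{e_j}$ there are constants $x_a>0$ with
\[
 \sum_ax_aR_{v_a}^*R_{v_a}\big|_{H_n}=\frac{d_{\gamma(n+e_j)}}{d_{\gamma(n)}}\ge1 .
\]
Multiply this identity by $b(n)$ and commute $b$ past $R_{v_a}$. We find that $b(n)$ is within $Ce^{-\varepsilon n_j}$ of the image of $b(n+e_j)$ under a unital completely positive map. Thus $\|b(n)\|\le\|b(n+e_j)\|+Ce^{-\varepsilon n_j}$. If $\sigma_J(b)=0$, then iteration and Proposition \ref{prop:kernel} give
\begin{equation}\label{eq:decay}
 \|b(n)\|\le C'\sum_{j\in J}e^{-\varepsilon n_j}.
\end{equation}
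Applied to each singleton, this proves the last assertion.

For the first, let $\sigma_J(b)=0$ and $F(y)=\sum t_b(n)y^n$. By Proposition \ref{prop:zeta}, $F(y)\prod(1-y_i)^{m_i}$ is holomorphic on a polydisc of radius greater than one. Taking the polar part at $y_j=1$ for each $j\in J$ in turn, write $F=F_0+\sum_{j\in J}F_j$. Here $F_j$ has no pole along $y_j=1$, and the coefficients of $F_0$ are polynomials in $(n_j)_{j\in J}$ when the other coordinates are fixed.

Fix those other coordinates, and let $(n_j)_{j\in J}$ tend to infinity along a ray in the interior of $\NN^J$. The coefficients of each $F_j$ tend to zero, and so do those of $F$ by \eqref{eq:decay}. The polynomials must therefore vanish, and $F_0=0$. Finally, $F_j$ does not contribute to $\tau_k$, since $k_j>0$.
\end{proof}

Since $\ker\sigma_i\subset\ker\sigma_J$ for $i\in J$, all the $\tau_k$ are functionals on $\sigma(\Pan)\subset\Sigma$. The $\delta_i$ also descend to this algebra. We extend both to matrices in the usual way.

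\begin{theorem}\label{thm:local}
If a square matrix $b$ over $\Pan$ has invertible symbol $\sigma$, then
\[
 \Ind b=\sum_{0\neq k\in\NN^r}\frac{(-1)^{|k|}}{k!}\,\tau_k\big(\sigma^{-1}\delta^k(\sigma)\big).
\]
\end{theorem}

\begin{proof}
Let $c$ be the parametrix of Lemma \ref{lem:parametrix}. Then $\Ind b=\Tr(bc-cb)$. By Proposition \ref{prop:local}, $\zeta_{bc-cb}$ is holomorphic at $0$ and takes this value there. For small $z$ with positive real parts, the trace property gives
\[
 \zeta_{bc-cb}(z)=\zeta_{c(\theta_z(b)-b)}(z).
\]
The operators $c\,\theta_w(b)$ satisfy Definition \ref{def:an} uniformly for small $w$. By Proposition \ref{prop:zeta}, $\zeta_{c\theta_w(b)}(z)\prod z_i^{m_i}$ is jointly holomorphic near $(w,z)=0$. We may therefore substitute $\theta_w(b)=\sum_k(-w)^k\delta^k(b)/k!$, set $w=z$, and take the constant term of the Laurent series.
\end{proof}

With Proposition \ref{prop:DO}, this completes the proof of Theorem \ref{thm:A}.

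\section{The topological index}\label{sec:top}

In this section $0<q\le1$. Using the classical representations of $G$, let $X$ be the set of linear functionals on $\bigoplus_iH_{e_i}$ of the form
\[
 (v_i)\longmapsto\sum_it_i^{1/2}\ip{\xi,gv_i},\qquad g\in G,\quad t_i\ge0,\quad\sum t_i=1 .
\]
For $G=K\times K$, the real structures identify this with the space of the introduction. Let $U_J\subset X$ be the stratum on which $t$ has support $J$. It is the product of an open simplex with $Y_J=G_J\backslash G$, where $G_J\subset L_J$ is the common kernel of the characters $\gamma_j$, $j\in J$. For a locally compact space $U$ we write $K_j(U)=KK^j(C_0(U),\CC)$.

The group $G_J$ is a Poisson--Lie subgroup. The quantization $C(Y_{J,q})\subset C(G_q)$ is the closed span of the $c_{y,v}$ for which $L_J$ acts on $y$ by a character $\gamma(m)$, $m\in\ZZ^J$. We use the following result.

\begin{theorem}[Neshveyev--Tuset {\cite[\S\S5--6]{NT12}}]\label{thm:NT}
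The algebras $C(Y_{J,q})$ form a continuous field, whose continuous sections are generated by continuous families of matrix coefficients. For a compact interval $Q\subset(0,1]$, evaluation of the sections over $Q$ at any point is a $KK$-equivalence.
\end{theorem}

The side of the quotient and the order of the coproduct are reversed in \cite{NT12}. Each of these changes only replaces the algebras by their opposites.

\subsection{Passage to the classical limit}

Let $\pi_J\in\Psi$ be the projection onto $\bigoplus_{n\in\NN^J}H_n$.

\begin{lemma}\label{lem:corner}
We have $\sigma_J(\pi_J\Psi\pi_J)\cong C(Y_{J,q})$. For $\Psi_Q$, the image is the algebra of continuous sections over $Q$.
\end{lemma}

\begin{proof}
For $n\in\NN^J$ the space $p_JH_n$ is a line. Consider a tensor operator $T$ of degree $m\in\ZZ^J$ with components in $\Psi$. Its compressions over $\NN^J$ are functionals on $V$, and converge to $\ip{y,\cdot\,}$ for a vector $y$ on which $L_J$ acts by $\gamma(m)$. By \eqref{eq:Ad},
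\[
 \sigma_J(\pi_JT_v\pi_J)=\sh^m\otimes c_{y,v},
\]
with $\sh^m$ acting on $\ell^2(\ZZ^J)$. Every such $y$ occurs. Indeed, by Corollary \ref{cor:compress}(3), $\ip{y,\cdot\,}$ is the compression of an intertwiner $V\otimes H_n\to H_{n+m}$ for some large $n\in\NN^J$. The construction \eqref{eq:Wick} extends it to a tensor operator over $\Psi$ with the same compression at all points of $n+\NN^J$.

The factor $\sh^m$ can be dropped without changing norms, because $c_{y,v}$ transforms by the character $\gamma(m)$ under translation by the maximal torus. This proves the first claim. For $\Psi_Q$, the image consists of continuous sections, as one sees on polynomials in the generators. It is a closed $C(Q)$-module which maps onto every fibre, so it contains all continuous sections.
\end{proof}

A \emph{complex} will mean a nonempty family $\sC$ of subsets of $I$ which is closed under taking subsets. Let $\Psi(\sC)$ be the closed ideal generated by the $\pi_J$, $J\in\sC$, and let $X(\sC)$ be the closed set $\bigcup_{J\in\sC}U_J$. The smallest complex $\{\emptyset\}$ gives $\KK$ and the empty set. The largest gives $\Psi$ and $X$.

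\begin{lemma}\label{lem:series}
Let $J\ne\emptyset$ be maximal in $\sC$, and $\sC'=\sC\setminus\{J\}$. Then $\pi_J$ is a full projection in $\Psi(\sC)/\Psi(\sC')$, with corner $C(Y_{J,q})$. The analogous statement holds for $\Psi_Q$.
\end{lemma}

\begin{proof}
Fullness holds by definition. Let $f_\ell$ be the projection onto the $H_n$ with $\{i:n_i\ge\ell\}\in\sC'$. It belongs to $\Psi(\sC')$, being dominated by a finite sum of projections $\sum_aS_{v_a}\pi_{J'}S_{v_a}^*$ with $J'\in\sC'$. The closure of $\bigcup_\ell\Psi f_\ell$ is an ideal, since the generators are homogeneous, and so it equals $\Psi(\sC')$. Now $\pi_Jf_\ell=\pi_J(1-\chi_{J,\ell})$. By Proposition \ref{prop:kernel}, $\pi_J\Psi(\sC')\pi_J$ is the kernel of $\sigma_J$ on $\pi_J\Psi\pi_J$. Apply Lemma \ref{lem:corner}.
\end{proof}

\begin{proposition}\label{prop:deform}
The groups $K_*(\Psi(\sC)/\KK)$ for different $q\in(0,1]$ are canonically isomorphic, compatibly with the index maps.
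\end{proposition}

\begin{proof}
By Lemma \ref{lem:series} and Theorem \ref{thm:NT}, evaluation at any $q\in Q$ induces an isomorphism on the $K$-theory of $\Psi_Q(\sC)/\Psi_Q(\sC')$. By induction and the five lemma, the same is true for $\Psi_Q(\sC)/C(Q,\KK)$. Evaluation is a morphism from the extension by $C(Q,\KK)$ to the extension by $\KK$, so it respects the index. Restriction to subintervals shows that the isomorphisms do not depend on $Q$.
\end{proof}

\subsection{The duality map}

Now let $q=1$. The algebra $\Sigma$ is still noncommutative when $r>1$, but it is of type I by Lemma \ref{lem:series}, and hence nuclear. Let $t_i$ also denote the operator $N_i/\sum_jN_j$, taken to be zero on $H_0$.

\begin{lemma}\label{lem:Op}
There is a unital $*$-homomorphism $\Op$ from $C(X)$ to the Calkin algebra which sends the coordinate function $v\in H_{e_i}$ to $t_i^{1/2}S_v$. Its image commutes with $\Sigma$. If $f$ vanishes on $X(\sC)$, then $\Op(f)$ annihilates $\Psi(\sC)/\KK$.
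\end{lemma}

\begin{proof}
The $t_i$ commute with $\Psi$ modulo $\KK$. By Proposition \ref{prop:kernel},
\begin{equation}\label{eq:radial}
 b\prod_{j\in J}t_j^{1/2}\in\KK\qquad\text{for all }b\in\ker\sigma_J .
\end{equation}
For $v\in H_{e_i}$, the element $\sigma_i(S_v)$ is central in $\sigma_i(\Psi)$, by \eqref{eq:symbolS} and the commutativity of $C(G)$. Hence $t_i^{1/2}S_v$ is central in the subalgebra of the Calkin algebra generated by $\Sigma$ and the $t_i$.

Consider an irreducible representation of that subalgebra. The $t_i$ act by nonnegative scalars with sum one. Let $J$ be their support. By \eqref{eq:radial} the representation kills $\ker\sigma_J$. So the $S_v$ with $v\in H_{e_j}$, $j\in J$, act by a character of the algebra generated by the elements \eqref{eq:symbolS}. This is a subalgebra of $C(\mathbb T^J\times G)$, and the character is a point evaluation. Absorbing the point of $\mathbb T^J$ into the maximal torus of $G$, we find that $S_v$ acts by $\ip{\xi,gv}$ for some $g\in G$. The joint spectrum of the $t_i^{1/2}S_v$ thus lies in $X$, and functional calculus defines $\Op$.

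Note that $\Op(t_i)=t_i$. If $f$ vanishes on $X(\sC)$ and $J\in\sC$, then $f$ lies in the closed ideal generated by the $t_i$ with $i\notin J$. Hence $\pi_J\Op(f)=0$.
\end{proof}

We obtain a $*$-homomorphism $\psi(b\otimes f)=b\Op(f)$ from $(\Psi(\sC)/\KK)\otimes C(X(\sC))$ to the Calkin algebra. By nuclearity it defines an odd $K$-homology class. The slant product with this class is a map
\begin{equation}\label{eq:PD}
 K_j(\Psi(\sC)/\KK)\longrightarrow K_{j+1}(X(\sC)).
\end{equation}
The restriction of $\psi$ to the first tensor factor is the Busby invariant of $\Psi(\sC)$. So for $j=1$, the composition of \eqref{eq:PD} with the push-forward to a point is the index map.

To see that \eqref{eq:PD} is an isomorphism, we first examine a single stratum. Let $\Op_J=\pi_J\Op$, which is defined on $C(\overline U_J)$.

\begin{lemma}\label{lem:orientation}
The cap product with the restriction of $[\Op_J]$ to $U_J$ is an isomorphism $K^j(Y_J)\to K_{j+1}(U_J)$.
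\end{lemma}

\begin{proof}
By the Iwasawa decomposition, $\RR_{>0}U_J$ is an orbit of the complexification of $G$. So $U_J$ is a connected spin$^c$ manifold of odd dimension $2d-1$, homotopy equivalent to $Y_J$. By Poincar\'e duality, our class is $x\cap[U_J]$ for some $x\in K^0(Y_J)$. It is enough to show that $x$ has rank $\pm1$, since $x$ is then a unit. Up to sign, this rank is the pairing $\ip{\beta,[\Op_J]}$, where $\beta\in K^1(U_J)$ is the Bott class of a small oriented ball.

The cone $\sZ=\RR_{\ge0}\overline U_J$ is the closure of the orbit, and so is an affine variety of dimension $d$. Its coordinate ring is $\bigoplus_{n\in\NN^J}H_n$, graded by $|n|$. Let $h_k$ be the dimension of the part of degree $k$, so that
\[
 \deg\sZ=\Big[(1-y)^d\sum_kh_ky^k\Big]_{y=1}>0 .
\]
Choose linear forms $f_1,\dots,f_d$ with no common zero on $\sZ\setminus0$. They define a finite map $\sZ\to\CC^d$ of degree $\deg\sZ$, and a map $f/|f|:\overline U_J\to S^{2d-1}$. The preimage of a small generic ball in the sphere consists of $\deg\sZ$ balls in $U_J$, all with the same orientation. The generator of $K^1(S^{2d-1})$ therefore pulls back to $\pm(\deg\sZ)\beta$, extended by zero.

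That generator is given by Clifford multiplication. Let $\hat f_a$ be the linear combination of the operators $t_j^{1/2}S_v$ which corresponds to $f_a$, and let $\epsilon_a$ be exterior multiplication by the $a$th basis vector of $\CC^d$. The pairing of the pull-back with $[\Op_J]$ is the index of the Fredholm operator
\[
 \sum_a\big(\epsilon_a\otimes\hat f_a+\epsilon_a^*\otimes\hat f_a^*\big):\ \textstyle\bigwedge^{\mathrm{even}}\CC^d\otimes\pi_JH\to\bigwedge^{\mathrm{odd}}\CC^d\otimes\pi_JH .
\]
This operator preserves the difference between $|n|$ and the exterior degree. It is thus a direct sum of maps between finite dimensional spaces, and its index is
\[
 \sum_{l\in\ZZ}\ \sum_{k=0}^d(-1)^k\binom dkh_{l+k}=(-1)^d\deg\sZ .
\]
Hence $\ip{\beta,[\Op_J]}=\pm1$.
\end{proof}

\begin{theorem}\label{thm:top}
For every $q\in(0,1]$ and every complex $\sC$, Proposition \ref{prop:deform} and the map \eqref{eq:PD} give isomorphisms $K_j(\Psi(\sC)/\KK)\cong K_{j+1}(X(\sC))$. In particular $K_j(\Sigma)\cong K_{j+1}(X)$, and the index map is the push-forward $K_0(X)\to\ZZ$.
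\end{theorem}

\begin{proof}
We may take $q=1$, and we argue by induction on $\sC$. Both groups vanish for $\sC=\{\emptyset\}$. With $J$ and $\sC'$ as in Lemma \ref{lem:series}, put
\[
 A=\Psi(\sC)/\KK,\quad A'=\Psi(\sC')/\KK,\quad B=C(X(\sC)),\quad B'=C_0(U_J).
\]
By Lemma \ref{lem:Op}, $\psi$ vanishes on $A'\otimes B'$. It induces classes on $A'\otimes(B/B')$ and $(A/A')\otimes B'$, and hence the vertical maps of a diagram with exact rows
\[
\begin{array}{ccccccc}
 K_j(A')&\to&K_j(A)&\to&K_j(A/A')&\to&K_{j-1}(A')\\
 \downarrow&&\downarrow&&\downarrow&&\downarrow\\
 K_{j+1}(X(\sC'))&\to&K_{j+1}(X(\sC))&\to&K_{j+1}(U_J)&\to&K_j(X(\sC')).
\end{array}
\]
The first two squares commute by naturality. For the third, observe that the direct sum of $A'\otimes(B/B')$ and $(A/A')\otimes B'$ is an ideal in $(A\otimes B)/(A'\otimes B')$, with quotient $(A/A')\otimes(B/B')$. The class on this ideal extends to the whole algebra. So the boundaries of its two summands add up to zero, which says that the third square commutes up to sign.

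By Lemma \ref{lem:series}, $K_j(A/A')=K^j(Y_J)$. For $i\in J$ and $v\in H_{e_i}$, the element $\pi_JS_v$ corresponds to $c_{\xi,v}\in C(Y_J)$, and these functions generate $C(Y_J)$. Since $t_i>0$ on $U_J$, we have $\pi_JS_v\Op(f)=\Op_J(c_{\xi,v}f)$ for $f\in B'$. The third vertical map is therefore the cap product of Lemma \ref{lem:orientation}. The five lemma completes the induction.
\end{proof}

Theorems \ref{thm:top} and \ref{thm:dense} together prove Theorem \ref{thm:B}.

\begin{remark}
Trivialize $T^*K$, and write a nonzero covector, up to scale, as $(g,\Ad^*_{g'}\sum t_i\omega_i)$ with $\sum t_i=1$. Sending it to $(t_i^{1/2}|gg'\xi_{\omega_i}\rangle\langle g'\xi_{\omega_i}|)_i$ defines a continuous surjection $S^*K\to X$, which is the symplectic contraction of \cite{HMM}. By Poincar\'e duality and push-forward, every classical elliptic symbol gives a class in $K_0(X)$. Theorem \ref{thm:B} realizes this class by a differential operator on $K_q$, whose index is the Atiyah--Singer index of the original symbol.
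\end{remark}

When $r=1$ there is a single stratum, and the index has a cohomological form.

\begin{corollary}\label{cor:BdM}
Let $r=1$, so that $\Sigma\cong C(Y_{I,q})$ is a quantization of the manifold $X$. Let $b$ be a square matrix over $\Psi$ with invertible symbol, and let $\sigma_{\mathrm{cl}}\in K^1(X)$ correspond to its symbol class under Theorem \ref{thm:NT}. With the conventions of \cite{BdM},
\[
 \Ind b=\int_X\operatorname{ch}(\sigma_{\mathrm{cl}})\operatorname{Td}(X).
\]
\end{corollary}

\begin{proof}
By Proposition \ref{prop:deform} we may take $q=1$. The manifold $X$ is the circle bundle of a negative line bundle over a flag manifold, so it is strictly pseudoconvex, and $H$ is its Hardy space. Multiplication by $c_{\xi,v}$ is $S_v(\dim H_n/\dim H_{n+1})^{1/2}$, which equals $S_v$ modulo $\KK$. Thus $\Psi$ is the Toeplitz algebra of $X$, and the formula is Boutet de Monvel's index theorem \cite{BdM}.
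\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}
Let $K=\SU(2)$. Then $X=S^*K$, and Corollary \ref{cor:BdM} applies to every elliptic differential operator on $\SU_q(2)$. Here is a family whose index can be seen directly.

We have $\Delta^\omega=q^{-(N+1)}$, and $Z=\Delta^\omega+\Delta^{-\omega}$ is the Casimir operator. Let $\eta\in V_\omega$ be a real unit vector of lowest weight, and put $a=c_{\eta,\eta}$ and $S=S_{\eta\otimes\eta}$. For $t\in\CC$, consider
\[
 P_t=(1-q^2)Z-t\,(Za-q\,aZ)\ \in\sD^\omega .
\]
To leading order, the twisted commutator removes the part of $a$ of degree $-1$. By \eqref{eq:mult}, the part of degree $1$ is $qS$ modulo $\KK$. Hence $P_t\Delta^{-\omega}\equiv(1-q^2)(1-tS)$.

For $k,l\ge0$, consider the vectors whose two legs are $k$ and $l$ steps above the lowest weight. On their span, $S$ is a unilateral weighted shift. The squares of its weights are
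\[
 q^{k+l}\,\frac{[n+1-k]\,[n+1-l]}{[n+1]^2},\qquad n\ge\max(k,l),
\]
which are bounded by $q^{2(k+l)}$ and converge to it. It follows that $P_t:H^\omega\to H^0$ is elliptic exactly when $|t|\notin\{1,q^{-1},q^{-2},\dots\}$. Its index is zero for $|t|<1$, and
\[
 \Ind P_t=-\frac{m(m+1)}2\qquad\text{for }q^{1-m}<|t|<q^{-m},\quad m\ge1 .
\]
Passing to $H^s\to H^{s-\omega}$ multiplies $t$ by $q^{-2(s-\omega,\omega)}$. So the dependence on $s$ in Theorem \ref{thm:A} cannot be removed. It reflects the fact that the twisting acts nontrivially on principal symbols.
\end{example}

\begin{example}
Let $K=\SU(d+1)$, with highest root $\gamma$. The quantum projective space has coordinate algebra $\sO(\CP^d_q)=\bigoplus_n[V_{n\gamma}\otimes v_n]$, where $v_n$ is a unit vector fixed by $\mathrm U_q(d)$. Thus $L^2(\CP^d_q)$ is the space $H$ for $G=K$ and $r=1$. The space $X$ consists of the nilpotent matrices of rank one and norm one, and so is $S^*\CP^d$.

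Following the treatment of the Podle\'s sphere in \cite{MY}, call an element of $\sO(K_q)\#\sU_q(\mathfrak{sl}_{d+1})$ a differential operator on $\CP^d_q$ if it preserves $\sO(\CP^d_q)$. For any such $P$, the operator $Pq^{tN}$ is bounded on $H$ when $t$ is large. We claim that $Pq^{tN}\in\Pan$ whenever it is bounded.

The operator $Pq^{tN}$ is a component of a tensor operator whose components all have the form $P'q^{tN}$ with $P'$ differential. The compression of its part of degree $m$ is given by the bounded sequences
\[
 q^{tn}\ip{\xi\otimes v_{n+m},\,P'(\xi\otimes v_n)} .
\]
Write $P'$ as a polynomial in the generators of the enveloping algebra and the coefficients of the vector representation. Use Gelfand--Tsetlin bases in both legs of \eqref{eq:PW}, taking $\xi$ and $v_n$ to be basis vectors. By \eqref{eq:mult} and the formulas of \cite[\S7.3]{KS}, each generator changes a pattern by a bounded amount. Each coefficient is a sign determined by the change, times a power of $q$, times the square root of a quotient of products of $q$-numbers. The exponents and arguments are affine in the entries of the patterns.

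For large $n$, the sequence above is therefore $q^{tn}$ times a convergent Laurent series in a fractional power of $q^n$, with finite polar part. Being bounded, it converges exponentially, and Proposition \ref{prop:recognize} proves the claim.

Consequently, a square system $P$ of differential operators on $\CP^d_q$, with $Pq^{tN}$ bounded, has a principal symbol in matrices over a quantization of $C(S^*\CP^d)$. The operator $Pq^{tN}$ is Fredholm if and only if this symbol is invertible. Its index is then given both by Theorem \ref{thm:local} and by the integral over $S^*\CP^d$ in Corollary \ref{cor:BdM}. For the Podle\'s sphere, the symbol algebra is $C(\mathrm{SO}_q(3))$.
\end{example}

\appendix
\section{Asymptotics of Clebsch--Gordan coefficients}\label{sec:CG}

We prove Lemma \ref{lem:CG} by computing one expectation value of $M$ in two ways.

The Chevalley involution exchanges $E_k$ and $F_k$ and inverts the $\mathsf K_\nu$. It is a $*$-automorphism which reverses the coproduct, so it reduces the second estimate to the first. We may assume that $V=V_\mu$ is irreducible. We may also assume $q<1$, since for fixed $n$ the projections are continuous in $q$ and our constant will be uniform. Write $\lambda=\gamma(n)$, $L=L_J$ and $p=p_J$. Then $(\lambda,\alpha_k)\ge\ell$ for every simple root $\alpha_k$ which is not a root of $L$.

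Let $x\in V\otimes pV_\lambda$ be a unit highest weight vector for $L$. Its weight is $\lambda+\nu$ for some weight $\nu$ of $V$. Decompose $x=\sum x_{\nu'}$, where $x_{\nu'}$ lies in the isotypic component of type $V_{\lambda+\nu'}$ and $\nu'$ runs over the weights of $V$.

The vector $x_\nu$ is of highest weight for $G_q$, and so lies in the range of $p$. Suppose $x_{\nu'}\ne0$ with $\nu'\ne\nu$. Then $\nu'-\nu$ is a sum of simple roots. They cannot all be roots of $L$, for otherwise $x_{\nu'}$ would be an $L$-highest weight vector of weight $\lambda+\nu$ in a multiple of $pV_{\lambda+\nu'}$. Therefore
\begin{equation}\label{eq:gap}
 (\lambda,\nu'-\nu)\ge\ell .
\end{equation}

By \eqref{eq:M}, there is a constant $A>0$, depending only on $G$ and $\mu$, such that
\begin{equation}\label{eq:lower}
 \ip{x,Mx}\ge q^{A}\sum_{\nu'}q^{-2(\lambda,\nu')}\|x_{\nu'}\|^2 .
\end{equation}
On the other hand, $\ip{x,Mx}=\|\sR_{21}^{-1}x\|^2$. The terms of $\sR_{21}$ raise weights in the second leg. Such a term vanishes on $V\otimes pV_\lambda$ unless it raises them by a sum of roots of $L$, and the remaining terms make up the corresponding $R$-matrix of $L$. Hence $\ip{x,Mx}=\ip{x,M_Lx}$, where $M_L$ is the analogue of $M$ for $L$. Let $\Omega_L$ be the analogue of $\Omega$. Applying \eqref{eq:M} to $L$, and increasing $A$ if necessary, we get
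\begin{equation}\label{eq:upper}
 \ip{x,Mx}=q^{\Omega_L(\lambda)-\Omega_L(\lambda+\nu)}\ip{x,(q^{\Omega_L}\otimes1)x}\le q^{-A}q^{-2(\lambda,\nu)} .
\end{equation}

Put $y=\|x-x_\nu\|^2$. Equations \eqref{eq:gap}--\eqref{eq:upper} give $1-y+q^{-2\ell}y\le q^{-2A}$, that is,
\[
 y\le\frac{q^{-2A}-1}{q^{-2}-1}\,\vartheta(\ell)^2 .
\]
The fraction is bounded for $q\in Q\setminus\{1\}$, say by $C^2$. The operator $(1-p)(1\otimes p)$ is an $L$-intertwiner, so it attains its norm on a vector $x$ of the kind just considered. Thus $\|(1-p)(1\otimes p)\|\le C\vartheta(\ell)$.

If $C\vartheta(\ell)\ge1$ there is nothing more to prove. Otherwise $p$ is injective on the range of $1\otimes p$. Conversely, $1\otimes p$ is injective on the range of $p$. For its kernel there is an $L$-submodule, which if nonzero would contain a highest weight vector for $G_q$. But every such vector in $V\otimes V_\lambda$ has a nonzero component in $V\otimes\xi_\lambda$. The two projections therefore have the same rank, and so
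\[
 \|p-1\otimes p\|=\|(1-p)(1\otimes p)\|\le C\vartheta(\ell).
\]
This proves Lemma \ref{lem:CG}. \qed

\end{document}
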